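\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\\*}
\allowdisplaybreaks

\begin{document}

\title{Irregular rest states and non-unique Leray--Hopf solutions\\ of an evolutionary model for magnetoelasticity\\ without regularization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Eulerian model for incompressible magnetoelastic materials of Bene\v{s}ov\'a, Forster, Liu and Schl\"omerkemper with no artificial diffusion in the equation for the deformation gradient. We prove two results. (i) For the neo-Hookean energy, and for every energy $w(|F|^2)$ whose shear stress is increasing and unbounded, each smooth volume-preserving deformation is a uniform limit of bi-Lipschitz, nowhere $C^1$ equilibria with the same boundary values. Thus Lipschitz weak solutions of incompressible elastostatics are neither unique nor partially regular, and bounded sets of solutions of the evolution are not weakly closed. (ii) For strain-stiffening energies such as that of Fung and Demiray, the evolution has weak solutions satisfying the energy inequality, for every nonzero initial velocity of finite energy, in two and three dimensions, as long as the magnetization of the undeformed body stays regular. There are infinitely many of them, even for smooth data. Both proofs use convex integration and rest on the Poynting effect in simple shear.
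\end{abstract}

\section{Introduction}

A magnetoelastic body changes its shape when it is magnetized, and its magnetization responds in turn to the deformation. Bene\v{s}ov\'a, Forster, Liu and Schl\"omerkemper \cite{BFLS} describe this interaction at large strains by a system posed entirely in the current configuration. It couples a Navier--Stokes equation for the velocity $v$, a transport equation for the deformation gradient $F$ as in \cite{LW}, and a convected Landau--Lifshitz--Gilbert (LLG) equation for the magnetization $M$. They obtain weak solutions in two dimensions for small data and convex energies of quadratic growth, after adding a term $\kappa\Delta F$ to the transport equation. With this term, $F$ is no longer the gradient of a deformation and $\det F$ is not preserved. The physical case $\kappa=0$ lies outside their method, as do more realistic stored energies.

The theory for $\kappa>0$ was developed further in \cite{KKS,DKS,DSS}. For $\kappa=0$, classical solutions exist for short times or small data \cite{JLL}, and dissipative solutions exist in general \cite{KS}. Weak solutions for large data are a well-known problem even when $M$ is constant; see the recent account in \cite{WXY}. The available results require $F-\mathbb I$ to be uniformly small \cite{HL,WXY}, change the rheology \cite{LM,BLM}, or weaken the meaning of the equation for $F$ \cite{CGS}. The obstacle is that the stress is nonlinear in $F$, for which only weak convergence is available. One would hope that the balance of momentum and the ellipticity of the material supply the missing compactness, as they do near the identity \cite{HL}.

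In this article we show that at finite strain the balance of momentum is far less restrictive than this. Our first result, Theorem~\ref{thm:rest}, concerns the rest states of the model. These solve the equations of incompressible nonlinear elastostatics, whose regularity and uniqueness are classical questions \cite{Ball}. Smooth equilibria with affine boundary values on a star-shaped domain are affine \cite{KnS}, and planar Lipschitz minimizers are partially regular under a non-degeneracy condition \cite{EG}. In the other direction, M\"uller and \v{S}ver\'ak \cite{MS03} found Lipschitz, nowhere $C^1$ critical points of a quasiconvex integrand, and Sz\'ekelyhidi \cite{Sz} did so for a polyconvex one. Their integrands are designed around a given configuration of matrices and are not stored energies of elastic materials. For the natural integrands $g(\det F)$ one has rigidity instead \cite{GT}. We prove that the \emph{neo-Hookean} material, in every dimension $d\ge2$, has bi-Lipschitz equilibria that are nowhere $C^1$, and that these approximate every smooth volume-preserving deformation. In the plane the result covers every isotropic incompressible material with increasing and unbounded shear stress. To our knowledge, no such equilibria were known for any standard model of elasticity.

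Our second result, Theorem~\ref{thm:evol}, concerns the evolution with $\kappa=0$ for energies that stiffen faster than any power. We construct weak solutions that satisfy the energy inequality, in two and three dimensions, with no smallness condition on the velocity. In these solutions $F$ is the gradient of a volume-preserving Sobolev homeomorphism. They are not unique, even for smooth data. Hence the weak--strong uniqueness that one expects for polyconvex energies, cf.\ \cite{DST} for polynomial growth, fails for these materials in spite of the viscosity.

Both proofs start from Rivlin's relation for the Poynting effect \cite{Riv}: in a simple shear of amount $r$, the normal stress difference is $r$ times the shear stress. A thin and strongly sheared layer therefore carries almost pure tension. For Theorem~\ref{thm:rest} we combine such layers into a recurrent sequence of laminations. It plays the role of the $T_N$-configurations of \cite{MS03,Sz}, but it recurs only modulo the pressure. The Baire category argument that follows is taken from \cite{Kir,DLS}, and the use of flows to build volume-preserving laminates from \cite{MS99}. For Theorem~\ref{thm:evol} the layers act like the Mikado flows of \cite{DS}. They are concentrated so as to cost little dissipation, in the spirit of \cite{BV,BMS}. Convex integration has been applied to other Oldroyd-type systems in \cite{LQZZ}.

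Section~\ref{sec:model} presents the model and Section~\ref{sec:main} the results. The two theorems are proved in Sections~\ref{sec:rest} and~\ref{sec:evol}. The four lemmas used there are proved in Section~\ref{sec:lemmas}.

\section{Presentation of the model}\label{sec:model}

Let $\Omega\subset\R^d$ be the current configuration and $Q=\Omega\times(0,T)$. We take $\kappa=0$, no external field, a viscosity $\nu>0$, and the magnetic constants as normalized in \cite{BFLS}. The system then reads
\begin{align}
&\partial_tv+(v\cdot\nabla)v+\nabla p-\nu\Delta v=\dv\big(W'(F)F^\top-\nabla M\odot\nabla M\big),\qquad \dv v=0,\label{mom}\\
&\partial_tF+(v\cdot\nabla)F=\nabla v\,F,\label{Feq}\\
&\partial_tM+(v\cdot\nabla)M=-M\times\Delta M+\Delta M+|\nabla M|^2M,\qquad |M|=1,\label{LLG}
\end{align}
where $(\nabla M\odot\nabla M)_{ij}=\partial_iM\cdot\partial_jM$. On $\partial\Omega$ we require $v=0$ and a vanishing normal derivative of $M$. The initial values are $(v_0,F_0,M_0)$.

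Since \eqref{Feq} preserves the determinant, the stored energy $W$ matters only on $SL(d)$, where $|F|^2\ge d$. We consider the frame-indifferent, isotropic energies
\[
W(F)=w(|F|^2),\qquad W'(F)F^\top=\tau(B):=2w'(\tr B)\,B,\qquad B=FF^\top,
\]
with a positive function $w\in C^1([d,\infty))$. We always assume that the stress in simple shear,
\begin{equation}\label{W1}\tag{W1}
\sigma(r):=2r\,w'(d+r^2),\quad\text{is strictly increasing and unbounded on }[0,\infty).
\end{equation}
This holds for the neo-Hookean energy $\frac12|F|^2$ and for $|F|^m$ with $m>1$. It holds for every convex, strictly increasing $w$, and then $W$ is polyconvex. We call the material \emph{strain-stiffening} if, in addition,
\begin{equation}\label{W2}\tag{W2}
\lim_{s\to\infty}\frac{s\,w'(s)}{w(s)}=\infty .
\end{equation}
The standard example is the Fung--Demiray energy $w(s)=e^{s}$ \cite{Dem}. A strain-stiffening energy may agree with the neo-Hookean one on an arbitrarily large bounded set.

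We use the Frobenius norm and write $A^\circ=A-\frac1d(\tr A)\mathbb I$ and $Dv=\frac12(\nabla v+\nabla v^\top)$. The positive definite symmetric matrices of determinant one form the set $\mathcal P$, and the trace-free symmetric matrices form the space $\mathcal S$. For $S\in\mathcal S$ with largest eigenvalue $\mu$ and a corresponding unit eigenvector $e$, we have $|S|\le d\mu$. Hence, for $S\ne0$,
\begin{equation}\label{reduce}
|S-\mu(e\otimes e)^\circ|^2=|S|^2-(1+\tfrac1d)\mu^2<(1-d^{-2})|S|^2 .
\end{equation}

\section{Main results}\label{sec:main}

Let $L^2_{\dv}$ and $W^{1,2}_{0,\dv}$ be the closures in $L^2(\Omega)$ and $W^{1,2}(\Omega)$ of the solenoidal fields in $C_c^\infty(\Omega;\R^d)$.

\begin{defi}\label{def:weak}
Let $\Omega\subset\R^d$, $d=2,3$, be a bounded $C^\infty$-domain. A triple $(v,F,M)$ with
\begin{align*}
&v\in C([0,T];L^2_{\dv})\cap L^2(0,T;W^{1,2}_{0,\dv}),\\
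&F\in C([0,T];L^2),\quad \det F=1,\quad W(F)\in L^\infty(0,T;L^1),\quad \tau(FF^\top)\in L^1(Q),\\
&M\in W^{1,2}(0,T;L^2)\cap L^2(0,T;W^{2,2})
\end{align*}
is a \emph{weak solution} if it has the prescribed initial and boundary values, \eqref{LLG} holds almost everywhere, \eqref{Feq} holds in distributions, and \eqref{mom} holds when tested with solenoidal fields in $C_c^\infty(Q)$. It is a \emph{Leray--Hopf solution} if, for all $t\in[0,T]$,
\begin{equation}\label{energy}
E(t)+\int_0^t\!\!\int_\Omega\nu|\nabla v|^2+|M\times\Delta M|^2\,dx\,ds\le E(0),\qquad E=\int_\Omega\tfrac12|v|^2+W(F)+\tfrac12|\nabla M|^2\,dx.
\end{equation}
\end{defi}

For $v=0$ and constant $M$, the system reduces to $\dv(\tau(FF^\top)-p\mathbb I)=0$. We treat this equation with an arbitrary body force.

\begin{theorem}\label{thm:rest}
Let $d\ge2$, assume \eqref{W1}, and let $\Omega\subset\R^d$ be bounded, open and nonempty. Let $\bar X$ be a smooth volume-preserving diffeomorphism of $\R^d$ with bounded gradient, and let $f\in C^\infty(\R^d;\R^d)$. Then there is $\Lambda<\infty$ with the following property. For every $\eps>0$ there are a volume-preserving bi-Lipschitz homeomorphism $X$ of $\R^d$ and a pressure $p\in\bigcap_{q<\infty}L^q(\Omega)$ such that, with $F=\nabla X\circ X^{-1}$:
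\begin{enumerate}
\item[(i)] $X=\bar X$ outside $\bar X^{-1}(\Omega)$, $|X-\bar X|\le\eps$ everywhere, and $|F|\le\Lambda$ almost everywhere;
\item[(ii)] $\dv\big(W'(F)F^\top-p\mathbb I\big)+f=0$ in the sense of distributions in $\Omega$;
\item[(iii)] $X$ is not of class $C^1$ on any nonempty open subset of $\bar X^{-1}(\Omega)$.
\end{enumerate}
If $\bar X$ is affine and $f=0$, one can achieve (ii) in all of $\R^d$, with $p=0$ outside $\Omega$.
\end{theorem}

Since $X$ is bi-Lipschitz, (ii) is equivalent to the usual Lagrangian weak form of the equilibrium equations.

\begin{cor}\label{cor}
Assume \eqref{W1}, let $\Omega$ be as in Definition~\ref{def:weak}, and let $M_0$ be constant.
\begin{enumerate}
\item[(a)] There are time-independent Leray--Hopf solutions $(0,F,M_0)$ whose deformation is bi-Lipschitz and equals the identity near $\partial\Omega$, and for which $\int_\Omega W(F)-W(\mathbb I)\,dx$ is positive and arbitrarily small.
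\item[(b)] There is a sequence of time-independent Leray--Hopf solutions, bounded in $L^\infty$, whose weak$^*$ limit is smooth and is not a weak solution.
\end{enumerate}
\end{cor}

For the evolution we take $F_0=\mathbb I$, as in \cite{BFLS}. We fix $q_0>d+2$ and set
\[
\mathbb E=W^{1,q_0}(0,T;L^{q_0})\cap L^{q_0}(0,T;W^{2,q_0})\hookrightarrow C([0,T];C^1(\bar\Omega)).
\]
Our assumption on $M_0$ involves only the LLG equation in a body at rest:
\begin{equation}\label{M}\tag{M}
\text{for $v=0$, equation \eqref{LLG} has a solution $\bar M\in\mathbb E$ with $\bar M(0)=M_0$ and Neumann condition.}
\end{equation}
For any given $T$ this holds if the unit field $M_0$ satisfies the Neumann condition and is close to a constant in $W^{2,q_0}$; see the proof of Lemma~\ref{lem:LLG}.

\begin{theorem}\label{thm:evol}
Let $\Omega$ be as in Definition~\ref{def:weak} and $0<T<\infty$. Assume \eqref{W1}, \eqref{W2} and \eqref{M}. Let $F_0=\mathbb I$ and $v_0\in L^2_{\dv}\setminus\{0\}$. For every $\eps\in(0,T)$ there is a Leray--Hopf solution such that:
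\begin{enumerate}
\item[(i)] $F=(\nabla Y)^{-1}$, where $Y(\cdot,t)$ is a volume-preserving homeomorphism of $\bar\Omega$ whose inverse is a flow map of $v$;
\item[(ii)] $M\in\mathbb E$, $F\in C([0,T];L^q)$ and $v\in L^\infty(t_0,T;W^{1,q})$ for all $q<\infty$ and $t_0>0$, and $t_0=0$ is allowed if $v_0\in C_c^\infty(\Omega)$;
\item[(iii)] $|v|\le\eps$ in $\Omega\times[\eps,T]$.
\end{enumerate}
In particular, there are infinitely many Leray--Hopf solutions with these initial data.
\end{theorem}

We add some remarks on the scope of the two theorems.

\begin{rem}[Other materials]
For $d=2$, every frame-indifferent isotropic energy on $SL(2)$ is a function of $|F|^2$. For an isotropic material in $\R^3$, a plane strain $(X(a_1,a_2),a_3)$ has a block-diagonal stress that does not depend on $x_3$. It is therefore an equilibrium whenever $X$ is one for the restricted planar energy. Thus Theorem~\ref{thm:rest} gives bi-Lipschitz, nowhere $C^1$ equilibria in a cylinder for every isotropic material whose planar restriction satisfies \eqref{W1}. The Mooney--Rivlin material is an example, since its restriction is neo-Hookean.
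\end{rem}

\begin{rem}[The pressure]
The proof of Theorem~\ref{thm:rest} bounds $F$ pointwise, but not $p$. We impose no bound on the trace of the stress during the construction and recover it afterwards from a singular integral. This freedom is what allows the laminations to recur. We do not know whether the theorem holds with $p\in L^\infty$.
\end{rem}

\begin{rem}[Limits of the existence result]
Theorem~\ref{thm:evol} says that, under \eqref{W2}, the energy inequality can always be met but does not select the physical motion: by (iii), the body can almost stop at will. Condition \eqref{W2} makes the energy of a sheared layer negligible compared with its stress. We do not prove existence of Leray--Hopf solutions for large data for energies of polynomial growth, nor beyond a singularity of $\bar M$. For the neo-Hookean energy, Corollary~\ref{cor} shows that a compactness proof would have to use the strong convergence of the initial data, even if $F$ were known to be bounded.
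\end{rem}

\section{Proof of Theorem \ref{thm:rest}}\label{sec:rest}

Both theorems use the following oscillations. The parameter $t$ is needed only in Section~\ref{sec:evol}.

\begin{lemma}\label{lem:shear}
Let $n$ be a unit vector and let $h$ be smooth and $1$-periodic with mean zero. The following estimates hold uniformly as $\lambda\to\infty$.
\begin{enumerate}
\item[(a)] Let $b\perp n$ and $\alpha\in C_c^\infty(\R^d\times\R)$. There are volume-preserving diffeomorphisms $\psi_t$ of $\R^d$, smooth in $(x,t)$, with $\psi_t(x)=x$ for $(x,t)\notin\operatorname{supp}\alpha$ and $n\cdot(\psi_t(x)-x)=O(\lambda^{-2})$. For $k=0,1,2$ they satisfy
\[
\partial_t^k(\psi_t(x)-x)=O(\lambda^{-1}),\qquad
\partial_t^k\big(\nabla\psi_t(x)-\mathbb I-\alpha(x,t)h(\lambda n\cdot x)\,b\otimes n\big)=O(\lambda^{-1}).
\]
\item[(b)] Let $\Sigma$ be symmetric with $\Sigma n=0$, and let $\chi\in C_c^\infty(\R^d)$. There are smooth, symmetric, divergence-free fields $U$, supported in $\operatorname{supp}\chi$, with $U=\chi\,h(\lambda n\cdot x)\Sigma+O(\lambda^{-1})$.
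\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:rest}]
We keep the equilibrium equation exact and restore the constitutive law step by step. A \emph{state} is a pair $Z=(B,S)\in\mathcal P\times\mathcal S$, where $S$ stands for the trace-free part of the stress. Its \emph{residual} is
\[
R(Z)=S-\tau(B)^\circ .
\]

\step{Step 1: Moves}
Fix a unit vector $n$ and put $\Pi=\mathbb I-n\otimes n$. For $b\perp n$ let
\[
B^b=(\mathbb I+b\otimes n)B(\mathbb I+n\otimes b),\qquad\text{so that }(B^b)^{b'}=B^{b+b'} .
\]
Let $m=n\cdot Bn$, $b_0=-\Pi Bn/m$ and $B_0=B^{b_0}$. Then $B_0n=mn$, and for $\beta\perp n$ we obtain
\begin{equation}\label{Bbeta}
B^{b_0+\beta}=B_0+m(\beta\otimes\beta+\beta\otimes n+n\otimes\beta),\qquad
\Pi\,\tau(B^{b_0+\beta})n=2m\,w'(\tr B_0+m|\beta|^2)\,\beta .
\end{equation}
For $\beta\neq0$, the length of the last vector is $\sqrt m\,(r/r')\,\sigma(r')$, where $r=\sqrt m|\beta|$ and $r'=(r^2+\tr B_0-d)^{1/2}$. By \eqref{W1} and $\tr B_0\ge d$, this length increases strictly from $0$ to $\infty$ with $|\beta|$. Hence there is exactly one $b^*=b_0+\beta$ with
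\begin{equation}\label{leaf}
\Pi\,\tau(B^{b^*})n=\Pi Sn .
\end{equation}
Here $\beta$ is a nonnegative multiple of $\Pi Sn$. The vector $b^*$ is locally bounded and unique, so it depends continuously on $Z$. Put $S^*=\tau(B^{b^*})^\circ$. By \eqref{leaf}, $n$ is an eigenvector of $S-S^*$. Therefore
\begin{equation}\label{Sigma}
S-S^*=\Sigma^\circ\quad\text{for a symmetric $\Sigma$ with }\Sigma n=0 .
\end{equation}
For $\theta\ge0$ we define the continuous map
\[
\Phi_{n,\theta}(Z)=\big(B^{(1-\theta)b^*},\ S^*+\theta(S-S^*)\big).
\]
Thus $\Phi_{n,1}(Z)=Z$, and $\Phi_{n,0}(Z)$ has residual zero. The traction $\Pi Sn$ is the same for all the states $\Phi_{n,\theta}(Z)$. By the uniqueness in \eqref{leaf},
\begin{equation}\label{semigroup}
\Phi_{n,\theta'}\circ\Phi_{n,\theta}=\Phi_{n,\theta\theta'} .
\end{equation}
If $n$ is an eigenvector of $R(Z)$, then $b^*=0$ and
\begin{equation}\label{scale}
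\Phi_{n,\theta}(Z)=\big(B,\ \tau(B)^\circ+\theta R(Z)\big).
\end{equation}
In particular, states with residual zero are fixed by every $\Phi_{n,\theta}$. By \eqref{semigroup}, a nonzero residual therefore stays nonzero when $\theta>0$.

A \emph{move} is the passage from $Z$ to $\Phi_{n,\theta}(Z)$ for some $n$ and some $\theta\ge1$. Its \emph{arc} is $\{\Phi_{n,s}(Z):0\le s\le\theta\}$. A move describes a laminate with mean $Z$, in which the volume fraction $1/\theta$ is in the new state and the rest obeys the constitutive law. A \emph{chain} is a finite, possibly empty, sequence of successive moves. Its \emph{factor} is the product of their parameters $\theta$.

The moves \eqref{scale} have a large factor, but they enlarge the residual. The key fact is that a large residual can be made smaller again while the strain is steered at will.

\begin{lemma}\label{lem:return}
Let $L>d$ and let $V\subset\mathcal P$ be open and nonempty. There is $\rho_0$ such that every state $Z$ with $\tr B\le L$ and $|R(Z)|\ge\rho_0$ is joined by a chain to a state $Z'=(B',S')$ with $B'\in V$ and $|R(Z')|<\frac12|R(Z)|$.
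\end{lemma}

\step{Step 2: A bounded invariant set}
Choose a smooth symmetric field $\bar\T$ with $\dv\bar\T+f=0$, for instance a diagonal one. Let $\bar B=\bar F\bar F^\top$ with $\bar F=\nabla\bar X\circ\bar X^{-1}$. If $\bar X$ is affine and $f=0$, we take $\bar\T=\tau(\bar B)$. Fix $L>d+3$ and then $\rho$ so large that the states $(\bar B,\bar\T^\circ)(x)$, $x\in\bar\Omega$, lie in
\[
\OO=\{Z:\tr B<L,\ |R(Z)|<\rho\}.
\]
We also require that $\rho\ge\rho_0$ in Lemma~\ref{lem:return} for both of the sets
\[
V_1=\{\tr B<d+1\},\qquad V_2=\{d+2<\tr B<d+3\}.
\]
Then each point of the compact set $\mathcal C=\{\tr B\le L,\ |R|=\rho\}$ is joined by chains to each of the open sets $\OO_i=\{B\in V_i,\ |R|<\rho/2\}\subset\OO$, $i=1,2$. By continuity, the parameters of such a chain also work for nearby starting points. Hence finitely many lists of parameters suffice for all of $\mathcal C$. We can therefore fix a bounded open set $\mathcal B\subset\mathcal P\times\mathcal S$ that contains $\bar\OO$ and all arcs of these chains.

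Call a chain \emph{admissible} if its arcs lie in $\mathcal B$ and it ends in $\OO$. Let $\U$ be the set of starting points of admissible chains. It has three properties.
\begin{enumerate}
\item[(U1)] $\U$ is open, and $\OO\subset\U\subset\mathcal B$.
\item[(U2)] For each move $Z\mapsto\Phi_{n,\theta}(Z)$ in an admissible chain, $\Phi_{n,s}(Z)\in\U$ for $0<s\le\theta$.
\item[(U3)] From each $Z\in\U$ there are admissible chains with arbitrarily large factor. If $R(Z)\ne0$, they can be chosen to end in $\OO_1$, and also to end in $\OO_2$.
\end{enumerate}
Property (U1) follows from continuity. For (U2), the move with parameter $\theta/s$ takes $\Phi_{n,s}(Z)$ to $\Phi_{n,\theta}(Z)$ and has the same arc, by \eqref{semigroup}. Property (U3) is clear if $R(Z)=0$, since then $Z\in\OO$ and all moves fix $Z$. Otherwise an admissible chain from $Z$ ends in $\OO$ with a nonzero residual. We append a move \eqref{scale} into $\mathcal C$, whose arc lies in $\bar\OO$, and then a chain into $\OO_i$. We repeat this as often as we like. From the second round on, the move \eqref{scale} has $\theta>2$.

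\step{Step 3: Subsolutions and the realization of chains}
A \emph{subsolution} is a pair $(X,\T)$ with the following properties:
\begin{itemize}
\item $X=\psi\circ\bar X$, where $\psi$ is a smooth volume-preserving diffeomorphism equal to the identity outside a compact subset of $\Omega$, and $\sup|X-\bar X|<\eps$;
\item $\T-\bar\T\in C_c^\infty(\Omega)$ is symmetric and divergence-free;
\item the state $Z(x)=(B(x),\T^\circ(x))$ lies in $\U$ for all $x\in\Omega$, where $B=FF^\top$ and $F=\nabla X\circ X^{-1}$.
\end{itemize}
The pair $(\bar X,\bar\T)$ is a subsolution. Since $\U$ is bounded and $\det F=1$, the maps $X$ and $Y=X^{-1}$ are Lipschitz with a constant that depends neither on the subsolution nor on $\eps$. For $U=\T-\bar\T$, the equation $\dv U=0$ gives $\Delta\tr U=-d\,\dv\dv U^\circ$ in $\R^d$. As $U^\circ$ is uniformly bounded, the Calder\'on--Zygmund inequality yields
\begin{equation}\label{CZ}
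\|\T\|_{L^q(\Omega)}\le C_q\qquad\text{for all }q<\infty\text{ and all subsolutions.}
\end{equation}
We identify a subsolution with $(\nabla Y,\T)\in L^2(\Omega)$. Let $\mathcal X$ be the weak closure of the set of subsolutions. It is a compact metrizable space in the weak topology.

\smallskip
\emph{Claim. Let an admissible chain with factor $\Theta$ lead from $Z$ to $Z'$. For every $\eta>0$ and every neighborhood $\N'$ of $Z'$, there is a neighborhood $\N$ of $Z$ with the following property. Let the state of a subsolution lie in $\N$ on a nonempty open set $\omega\subset\Omega$. Then arbitrarily close to it in $\mathcal X$ there is a subsolution, with the same state outside $\omega$, whose state lies in $\N'$ on a nonempty open set $\omega'\subset\omega$ such that}
\begin{equation}\label{claim}
|\omega'|\le|\omega|/\Theta,\qquad\int_{\omega\setminus\omega'}|R(Z(x))|\,dx\le\eta|\omega| .
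\end{equation}

It suffices to treat one move $Z'=\Phi_{n,\theta}(Z)$ of an admissible chain, with $\theta>1$. Indeed, for the whole chain one selects the neighborhoods from the last move to the first, and then applies the single moves in order on the nested sets $\omega'$.

Write $Z=(B,S)$, and let $b^*$ and $\Sigma$ be as in \eqref{leaf} and \eqref{Sigma}. Choose $s\in(0,1)$ with $|R(\Phi_{n,s}(Z))|<\eta/4$, and let $\delta>0$ be small. Mollifying a two-valued function, we find a smooth $1$-periodic $h$ with mean zero and values in $[s-1,\theta-1]$ such that
\[
h=\theta-1\ \text{ on }I_1,\qquad h=s-1\ \text{ on }I_2,\qquad |I_1|+|I_2|>1-\delta,
\]
for nonempty open intervals $I_1,I_2\subset\R/\mathbb Z$. Since $1+h$ is positive with mean one, $|I_1|<1/\theta$. Choose $\chi\in C_c^\infty(\omega;[0,1])$ equal to $1$ on an open set $\omega_0$ with $|\omega\setminus\omega_0|<\delta|\omega|$.

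Let $\psi$ be given by Lemma~\ref{lem:shear}(a) with $b=-b^*$ and amplitude $\chi$, and let $U$ be given by Lemma~\ref{lem:shear}(b). Consider the pair $(\psi\circ X,\T+U)$. Its strain at the point $\psi(x)$ is $\nabla\psi(x)B(x)\nabla\psi(x)^\top$. Both $\psi(x)-x$ and $\lambda n\cdot(\psi(x)-x)$ are $O(\lambda^{-1})$. Hence its state at $x$ is
\[
\Big(B(x)^{-\chi hb^*},\ \T^\circ(x)+\chi h\,(S-S^*)\Big)+O(\lambda^{-1}),\qquad h=h(\lambda n\cdot x).
\]
If $\N$ is small and $\lambda$ is large, then on $\omega$ this is uniformly as close as we wish to $\Phi_{n,1+\chi h}(Z)$. Here $1+\chi h\in[s,\theta]$, so by (U2) the latter states lie in a fixed compact subset of $\U$. Thus the new pair is a subsolution, and it converges to $(X,\T)$ in $\mathcal X$ as $\lambda\to\infty$.

Put $\omega'=\{x\in\omega_0:\lambda n\cdot x\in I_1\}$. The new state lies in $\N'$ on $\omega'$, and $|\omega'|\to|I_1||\omega_0|$. On $\{x\in\omega_0:\lambda n\cdot x\in I_2\}$ the residual is at most $\eta/2$. The rest of $\omega$ has measure at most $3\delta|\omega|$ for large $\lambda$, and $R$ is bounded on $\U$. This gives \eqref{claim} for small $\delta$ and proves the claim.

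\step{Step 4: Two density statements}
First, for every $\eta>0$, the subsolutions with $\int_\Omega|R|\,dx<\eta$ are dense in $\mathcal X$. To see this, take any subsolution and let $\eta'>0$. By (U3), each state $Z(x)$ is the start of an admissible chain with factor larger than $1/\eta'$. By continuity, the claim applies on all sufficiently small balls around $x$, with $\eta'$ in place of $\eta$. Finitely many disjoint such balls cover $\Omega$ up to measure $\eta'$. Applying the claim in each of them, we obtain nearby subsolutions with $\int_\Omega|R|\,dx\le C\eta'$.

Second, let $2c_0>0$ be the distance between the compact sets
\[
\{G\in SL(d):|G^{-1}|^2\le d+1\}\quad\text{and}\quad\{G\in SL(d):d+2\le|G^{-1}|^2\le d+3\}.
\]
For a ball $\omega\subset\Omega$, let $\mathcal X_\omega$ consist of the elements of $\mathcal X$ for which the essential range of $\nabla Y|_\omega$ has diameter at most $c_0$. This condition is convex and closed in $L^2$, so $\mathcal X_\omega$ is closed in $\mathcal X$. We show that it has empty interior.

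Take any subsolution. If its residual vanishes on $\omega$, add to $\T$ a small nonzero symmetric divergence-free field in $C_c^\infty(\omega)$. Such a field is not everywhere a multiple of $\mathbb I$. Hence we may assume that $R(Z(x))\ne0$ for some $x\in\omega$. By (U3), there are admissible chains from $Z(x)$ to $\OO_1$ and to $\OO_2$. We apply the claim to them in two disjoint small balls near $x$. The resulting nearby subsolution has $B\in V_1$ and $B\in V_2$ on two nonempty open subsets of $\omega$. Since $\tr B=|(\nabla Y)^{-1}|^2$, it does not belong to $\mathcal X_\omega$.

\step{Step 5: The category argument}
The inclusion of $\mathcal X$ into $L^2(\Omega)$ with the norm topology is a pointwise limit of continuous maps, namely of finite-rank projections. By Baire's theorem, its points of continuity form a residual subset of $\mathcal X$. We choose such a point $(G,\T)$ that lies in none of the sets $\mathcal X_\omega$, where $\omega\subset\Omega$ runs through the balls with rational center and radius.

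By Step 4, there are subsolutions $(X_j,\T_j)$ that converge to it in $\mathcal X$ and satisfy $\int_\Omega|R(Z_j)|\,dx\to0$. By the choice of the point, $(\nabla Y_j,\T_j)\to(G,\T)$ strongly in $L^2(\Omega)$. Along a subsequence, the convergence holds almost everywhere, and $X_j\to X$ and $Y_j\to Y=X^{-1}$ uniformly. The limit $X$ is bi-Lipschitz and satisfies (i). Moreover, $\nabla Y=G$ and $\det G=1$ almost everywhere in $\Omega$.

With $F=G^{-1}$ we obtain $\T^\circ=\tau(FF^\top)^\circ$ almost everywhere in $\Omega$. Hence $\T=\tau(FF^\top)-p\mathbb I$, and $p\in L^q(\Omega)$ for all $q<\infty$ by \eqref{CZ}. Extended by $\bar\T$ outside $\Omega$, the field $\T$ satisfies $\dv\T+f=0$ in $\R^d$. This gives (ii) and the last assertion of the theorem. Finally, $\nabla Y$ oscillates by more than $c_0$ on every ball in $\Omega$, which gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
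If $F$ is a bounded equilibrium in $\Omega$ with $f=0$, then $(0,F,M_0)$ is a weak solution and \eqref{energy} holds with equality.

For (a), apply Theorem~\ref{thm:rest} on the unit ball with $\bar X=\mathrm{id}$ and $f=0$. The result is an equilibrium in $\R^d$ with compactly supported displacement. Its excess energy is positive. Indeed, $W(F)>W(\mathbb I)$ unless $F$ is a rotation, and a Lipschitz map whose gradient is almost everywhere a rotation is rigid. Now translate and rescale this equilibrium into a small ball in $\Omega$.

For (b), let $X^s$ be the flow of a nonzero solenoidal field $u\in C_c^\infty(\Omega)$, with Eulerian gradient $F^s$. For the same reason, $\int_\Omega W(F^s)\,dx$ is not constant in $s$. Its derivative $\int_\Omega W'(F^s)(F^s)^\top:\nabla u\,dx$ is therefore nonzero for some $s$, and then $(0,F^s,M_0)$ is not a weak solution. Apply Theorem~\ref{thm:rest} with $\bar X=X^s$, $f=0$ and $\eps=1/j$. The inverse maps $Y_j$ are uniformly Lipschitz and converge uniformly to $\bar X^{-1}$. By the weak continuity of minors, $F_j=\operatorname{adj}\nabla Y_j\rightharpoonup F^s$ weakly$^*$ in $L^\infty$.
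\end{proof}

\section{Proof of Theorem \ref{thm:evol}}\label{sec:evol}

\begin{proof}[Proof of Theorem \ref{thm:evol}]
We solve \eqref{Feq} and \eqref{LLG} exactly at every stage and remove the error in \eqref{mom} by iteration.

\step{Step 1: Motions and their defect}
A \emph{motion} is the flow map $X$, with $X(\cdot,0)=\mathrm{id}$, of a solenoidal field $v$ that is smooth on $\bar\Omega\times(0,T]$, vanishes on $\partial\Omega$, and satisfies
\[
v\in C([0,T];L^2_{\dv})\cap L^2(0,T;W^{1,2})\cap L^1(0,T;C^k(\bar\Omega))\quad\text{for all }k,\qquad v(0)=v_0 .
\]
We write $Y(\cdot,t)=X(\cdot,t)^{-1}$, $F=(\nabla Y)^{-1}$, $\tau=\tau(FF^\top)$ and $\dot v=\partial_tv+(v\cdot\nabla)v$. Then $F$ solves \eqref{Feq} with $F_0=\mathbb I$. The magnetization is supplied by the following lemma.

\begin{lemma}\label{lem:LLG}
Assume \eqref{M}. There are $r_0>0$ and a bounded continuous map $v\mapsto M[v]$ from $\{v:\|v\|_{L^{q_0}(Q)}<r_0\}$ into $\mathbb E$ with the following property. If also $v\in L^2(0,T;W^{1,2}_{0,\dv})$, then $M=M[v]$ solves \eqref{LLG} with its initial and boundary conditions, and
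\begin{equation}\label{Menergy}
\tfrac12\|\nabla M(t)\|_{L^2}^2+\int_0^t\|M\times\Delta M\|_{L^2}^2\,ds\le\tfrac12\|\nabla M_0\|^2_{L^2}+C_1\int_0^t\|\nabla v\|_{L^2}\,ds,
\end{equation}
with a constant $C_1$ independent of $v$.
\end{lemma}

By \eqref{Menergy}, the energy inequality \eqref{energy} holds at time $t$ as soon as
\[
\mathcal G(t):=\tfrac12\|v_0\|_{L^2}^2-\tfrac12\|v(t)\|_{L^2}^2-\int_\Omega W(F(t))-W(\mathbb I)\,dx-\int_0^t\nu\|\nabla v\|_{L^2}^2+C_1\|\nabla v\|_{L^2}\,ds
\]
is nonnegative. For a motion, $\mathcal G$ is continuous. The \emph{defect} of a motion with $\|v\|_{L^{q_0}(Q)}<r_0$ is the distribution
\[
\mathcal D=\dot v-\dv\big(2\nu Dv+\tau-\nabla M[v]\odot\nabla M[v]\big).
\]
For a distribution $g$ on $Q$, let $\|g\|_*$ be the infimum of $\|R\|_{L^1(Q)}$ over all $R\in L^1(Q;\mathcal S)$ such that $g-\dv R$ vanishes on solenoidal test fields. Then $\|\dv A\|_*\le\|A\|_{L^1(Q)}$ for every symmetric $A$. By Korn's inequality and the Lax--Milgram lemma, we can solve $\dv Du=g$ with $u\in W^{1,2}_0(\Omega)$ at each time. Hence
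\begin{equation}\label{star}
\|g\|_*\le C\|g\|_{L^1(0,T;W^{-1,2})} .
\end{equation}

\step{Step 2: The first motion}
We construct a motion with
\begin{equation}\label{invariant}
\|v\|_{L^{q_0}(Q)}<r_0/2,\qquad \mathcal G>0\ \text{ on }(0,T],\qquad\|\mathcal D\|_*<\infty,
\end{equation}
and with $v=0$ for $t\ge\eps$. Put $u_1=0$. For $j\ge2$, choose solenoidal $u_j\in C_c^\infty(\Omega)$ with
\[
\|u_j-(1-2^{-j})v_0\|_{L^2}\le2^{-j-1}\|v_0\|_{L^2}.
\]
Let $\eps>t_1>t_2>\dots\to0$. On $[t_{j+1},t_j]$ let $v=\zeta_ju_j+(1-\zeta_j)u_{j+1}$, where $\zeta_j(t)$ is smooth, rises monotonically from $0$ to $1$, and is constant near the endpoints. Put $v=0$ for $t\ge t_1$. Then $\partial_tv\in L^1(0,T;L^2)$ and $v(0)=v_0$, and
\[
\tfrac12\|v_0\|_{L^2}^2-\tfrac12\|v(t)\|^2_{L^2}\ge2^{-j-3}\|v_0\|_{L^2}^2\qquad\text{for }t\in[t_{j+1},t_j].
\]
On this interval, each $C^k$-norm of $v(t)$ has a bound that does not depend on the choice of the times. We may therefore take the $t_j$ so small that $v$ generates a motion, that $\|v\|_{L^{q_0}(Q)}<r_0/2$, and that the remaining terms of $\mathcal G$ total less than $2^{-j-3}\|v_0\|^2_{L^2}$ on $(0,t_j]$. For the elastic term we use $|F(t)-\mathbb I|\le\exp(\int_0^t\|\nabla v\|_{L^\infty}ds)-1$. Since $\mathcal G$ is constant for $t\ge t_1$, and by \eqref{star}, we obtain \eqref{invariant}.

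If $v_0\in C_c^\infty(\Omega)$, we take instead $v=\zeta(t/t_1)v_0$. Here $\zeta$ is smooth and nonincreasing, with $\zeta(0)=1$, $\zeta'(0)<0$ and $\zeta=0$ on $[1,\infty)$. The kinetic energy then drops by at least a fixed positive multiple of $\min(t/t_1,1)$, while the other terms of $\mathcal G$ are $O(\min(t,t_1))$. So \eqref{invariant} again holds for small $t_1$.

\step{Step 3: Iteration}
The next lemma produces a definite part of any prescribed stress at negligible cost in energy and dissipation.

\begin{lemma}\label{lem:bands}
Assume \eqref{W1} and \eqref{W2}. There is $c=c(d)>0$ with the following property. Given a motion $X$ and a nonzero $R\in L^1(Q;\mathcal S)$, there is $t_*>0$ such that for all $\eta>0$ and $q\in[2,\infty)$ one can find a motion $X'$, equal to $X$ for $t\le t_*$, with
\begin{gather}
|X'-X|+|Y'-Y|+|v'-v|+|\dot v'-\dot v|\le\eta\quad\text{in }Q,\label{b1}\\
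\|\nabla v'-\nabla v\|_{L^q}+\|F'-F\|_{L^q}+\|W(F')-W(F)\|_{L^1}\le\eta\quad\text{at every time},\label{b2}\\
\|\tau'-\tau\|_{L^1(Q)}\le3\|R\|_{L^1(Q)},\qquad\|\dv(R-\tau'+\tau)\|_*\le(1-3c)\|R\|_{L^1(Q)} .\label{b3}
\end{gather}
\end{lemma}

Let $X_1$ be the motion from Step 2, and suppose that $X_j$ satisfies \eqref{invariant}. If $\|\mathcal D_j\|_*=0$, put $X_{j+1}=X_j$. Otherwise choose $R$ that represents $\mathcal D_j$ and satisfies $\|R\|_{L^1}\le(1+c)\|\mathcal D_j\|_*$. Let $X_{j+1}$ be given by Lemma~\ref{lem:bands} with $q=j+1$ and a small $\eta\le2^{-j}\eps$. On solenoidal test fields,
\begin{align*}
\mathcal D_{j+1}={}&\dv(R-\tau_{j+1}+\tau_j)+(\dot v_{j+1}-\dot v_j)-2\nu\dv D(v_{j+1}-v_j)\\
&+\dv\big(\nabla M[v_{j+1}]\odot\nabla M[v_{j+1}]-\nabla M[v_j]\odot\nabla M[v_j]\big).
\end{align*}
The last three terms tend to zero in $\|\cdot\|_*$ as $\eta\to0$, by \eqref{star}, \eqref{b1}, \eqref{b2} and Lemma~\ref{lem:LLG}. For small $\eta$, \eqref{b3} therefore gives
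\begin{equation}\label{geom}
\|\mathcal D_{j+1}\|_*\le(1-c)\|\mathcal D_j\|_*,\qquad\|\tau_{j+1}-\tau_j\|_{L^1(Q)}\le C\|\mathcal D_j\|_* .
\end{equation}
The functions $\mathcal G_{j+1}$ and $\mathcal G_j$ agree on $(0,t_*]$ and differ by $O(\eta)$ on $[t_*,T]$. On the latter interval $\mathcal G_j$ has a positive minimum, and $t_*$ does not depend on $\eta$. Thus $X_{j+1}$ satisfies \eqref{invariant} if $\eta$ is small enough.

\step{Step 4: Passage to the limit}
By \eqref{b1}, the sequences $X_j$, $Y_j$ and $v_j-v_1$ converge uniformly. We denote the limits by $X$, $Y$ and $v-v_1$. By \eqref{b2}, for every $q<\infty$,
\begin{gather*}
v_j-v_1\to v-v_1\ \text{ in }C([0,T];W^{1,q}_0),\qquad F_j\to F\ \text{ in }C([0,T];L^q),\\
W(F_j)\to W(F)\ \text{ in }C([0,T];L^1).
\end{gather*}
By \eqref{geom}, $\tau_j$ is a Cauchy sequence in $L^1(Q)$. Its limit is $\tau(FF^\top)$, because a subsequence of $F_j$ converges almost everywhere. By Lemma~\ref{lem:LLG}, $M[v_j]\to M:=M[v]$ in $\mathbb E$.

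These convergences allow us to pass to the limit in \eqref{Feq} and in $\mathcal D_j$. Since $\|\mathcal D_j\|_*\to0$, the triple $(v,F,M)$ is a weak solution with the given data. Moreover, $\mathcal G=\lim\mathcal G_j\ge0$, so it is a Leray--Hopf solution. The relations $X_j\circ Y_j=Y_j\circ X_j=\mathrm{id}$, $\partial_tX_j=v_j\circ X_j$, $\nabla Y_j=\operatorname{adj}F_j$ and $\det F_j=1$ persist in the limit, which gives (i). Assertions (ii) and (iii) follow from the properties of $v_1$ and from $|v-v_1|\le\eps$.

Finally, no single solution satisfies (iii) for arbitrarily small $\eps$, since $v(t)\to v_0\ne0$ as $t\to0$. Hence there are infinitely many solutions.
\end{proof}

\section{Proofs of Lemmas \ref{lem:shear}--\ref{lem:bands}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:shear}]
Let $\Gamma$ be periodic with $\Gamma''=h$, and write $\partial_e=e\cdot\nabla$.

(a) Put $A=\lambda^{-2}\alpha\,\Gamma(\lambda n\cdot x)$. For fixed $t$, let $\psi_t$ be the time-one map of the divergence-free field $(\partial_nA)b-(\partial_bA)n$. With $\mu=\lambda^{-1}$ and $y=\lambda n\cdot x$, its trajectories solve
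\[
x'=\mu\,\alpha\,\Gamma'(y)b+\mu^2\,\Gamma(y)\big((\partial_n\alpha)b-(\partial_b\alpha)n\big),\qquad y'=-\mu\,\Gamma(y)\,\partial_b\alpha .
\]
Regard this as a system for independent variables $(x,y)\in\R^d\times\R/\mathbb Z$. It depends smoothly on $(t,\mu)$, including at $\mu=0$. Taylor expansion in $\mu$ gives
\[
\psi_t(x)=x+\lambda^{-1}\alpha(x,t)\,\Gamma'(\lambda n\cdot x)\,b+\lambda^{-2}\,\varrho(x,t,\lambda n\cdot x,\lambda^{-1}).
\]
Here $\varrho$ is smooth, periodic in its third argument, and zero for $(x,t)\notin\operatorname{supp}\alpha$. All the estimates follow by differentiation.

(b) By linearity, we may assume that $\Sigma=e\otimes e$ with $e\perp n$. With $A=\lambda^{-2}\chi\,\Gamma(\lambda n\cdot x)$, take the Airy field
\[
U=\partial_n^2A\;e\otimes e-\partial_n\partial_eA\,(e\otimes n+n\otimes e)+\partial_e^2A\;n\otimes n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:return}]
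We find the limit of the moves for large stresses, and then show that the limit system is controllable.

\smallskip\noindent{\bf The limit moves.}
Let $(B,S)$ be a state and $n$ a unit vector with $g:=\Pi Sn\ne0$. Put $\hat g=g/|g|$. For $\gamma>0$ define
\[
\Psi_{n,\gamma}(B,S)=\big(B^{-\gamma\hat g},\ S-\gamma|g|\,(\hat g\otimes\hat g)^\circ\big).
\]
This map is continuous on the open set $\{g\neq0\}$. We assert that whenever $(B_k,S_k)\to(B,S)$ and $\rho_k\to\infty$, there are $\theta_k>1$, for large $k$, such that
\begin{equation}\label{limitmove}
\Phi_{n,\theta_k}(B_k,\rho_kS_k)=(B_k',\rho_kS_k')\quad\text{with}\quad(B_k',S_k')\to\Psi_{n,\gamma}(B,S).
\end{equation}
Indeed, let $m_k$, $\beta_k$, $b_k^*$ and $S_k^*$ belong to the state $(B_k,\rho_kS_k)$, and put $g_k=\Pi S_kn$. Since $\rho_k|g_k|\to\infty$, formulas \eqref{Bbeta} and \eqref{leaf} show that $|\beta_k|\to\infty$ and $b_k^*/|\beta_k|\to\hat g$. They also give $2w'(\tr B_k^{b_k^*})=\rho_k|g_k|/(m_k|\beta_k|)$. Hence, by \eqref{Bbeta},
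\[
\frac{\tau(B_k^{b_k^*})}{\rho_k|\beta_k|}=|g_k|\,\frac{B_k^{b_k^*}}{m_k|\beta_k|^2}\longrightarrow|g|\,\hat g\otimes\hat g .
\]
This is the Poynting effect. Choose $\theta_k=1+\gamma/|\beta_k|$. Then $(1-\theta_k)b_k^*\to-\gamma\hat g$, and
\[
S_k'=\theta_kS_k-\frac{\gamma\,S_k^*}{\rho_k|\beta_k|}\longrightarrow S-\gamma|g|(\hat g\otimes\hat g)^\circ,
\]
which proves \eqref{limitmove}.

\smallskip\noindent{\bf Controllability.}
Let $\mathcal A$ be the set of states that can be taken into $V\times\{|S|<\frac12\}$ by finitely many maps $\Psi_{n,\gamma}$. This set is open. We show that it contains every state with $S\ne0$.

Let $e_1,\dots,e_d$ be an orthonormal eigenbasis of $S$, with eigenvalues $\mu_1\ge\dots\ge\mu_d$. For indices with $\mu_i\ne\mu_j$ and a small angle $\delta\ne0$, put
\begin{equation}\label{tilt}
n=\cos\delta\,e_j+\sin\delta\,e_i,\quad e=\cos\delta\,e_i-\sin\delta\,e_j,\quad\text{so that}\quad g=(\mu_i-\mu_j)\sin\delta\cos\delta\;e .
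\end{equation}

Suppose first that $0<|S|<\frac12$. Given $s\ne0$, choose the sign of $\delta$ so that $-|s|\hat g=se$. As $\delta\to0$ we have $|g|\to0$, and therefore
\[
\Psi_{n,|s|}(B,S)\to(EBE^\top,S),\qquad E=\mathbb I+s\,e_i\otimes e_j .
\]
Since $\mathcal A$ is open, $(EBE^\top,S)\in\mathcal A$ implies $(B,S)\in\mathcal A$. These matrices $E$ generate $SL(d)$. Indeed, if $i\ne j$ and $\mu_i=\mu_j$, there is $l$ with $\mu_l\neq\mu_i$, because $S\ne0$ is trace-free. Then $\mathbb I+s\,e_i\otimes e_j$ is the commutator of $\mathbb I+s\,e_i\otimes e_l$ and $\mathbb I+e_l\otimes e_j$. The group $SL(d)$ acts transitively on $\mathcal P$, and $V\times\{S\}\subset\mathcal A$. Hence $\mathcal P\times\{S\}\subset\mathcal A$.

For general $S\ne0$, use \eqref{tilt} with $i=1$ and $j=d$, and take $\gamma=\mu_1/|g|$. Then $\Psi_{n,\gamma}$ replaces $S$ by $S'=S-\mu_1(e\otimes e)^\circ$. For small $\delta$, \eqref{reduce} gives $|S'|^2<(1-d^{-2})|S|^2$. Also $S'\neq0$, since $e$ is not an eigenvector of $S$. After finitely many such steps we reach the previous case, whatever has happened to $B$.

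\smallskip\noindent{\bf Conclusion.}
Suppose that the lemma is false. Then there are states $Z_k=(B_k,\rho_kS_k)$ with $\tr B_k\le L$ and $\rho_k=|R(Z_k)|\to\infty$ that admit no such chain. Along a subsequence, $(B_k,S_k)\to(B,S)$ with $|S|=1$. Finitely many limit moves take $(B,S)$ to some $(B',S')\in V\times\{|S|<\frac12\}$. Applying \eqref{limitmove} to each of them in turn, we obtain chains from $Z_k$ to states $Z_k'$ with $B_k'\to B'$ and $R(Z_k')/\rho_k\to S'$. For large $k$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:LLG}]
Let $\mathbb E_0$ consist of the elements of $\mathbb E$ with zero initial value and zero normal derivative. The map
\[
(M,v)\mapsto\partial_tM+(v\cdot\nabla)M-\Delta M+M\times\Delta M-|\nabla M|^2M
\]
is smooth from $(\bar M+\mathbb E_0)\times L^{q_0}(Q)$ to $L^{q_0}(Q)$, and it vanishes at $(\bar M,0)$. Its derivative with respect to $M$ at this point has the principal part $\partial_t-A\Delta$, where $Az=z-\bar M\times z$. The matrix $A$ is continuous on $\bar Q$ and normal, with eigenvalues $1$ and $1\pm i$. After freezing and diagonalizing $A$, one has scalar heat equations whose coefficients have positive real part. Hence the Neumann problem is parabolic and satisfies the Lopatinskii--Shapiro condition.

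By the maximal regularity theorem of \cite{DHP}, $\partial_t-A\Delta$ is therefore an isomorphism from $\mathbb E_0$ onto $L^{q_0}(Q)$. The lower-order terms have coefficients in $L^{q_0}(Q)$, and $\mathbb E\hookrightarrow C([0,T];C^1(\bar\Omega))$. They are thus small perturbations on short time intervals, and the full derivative is an isomorphism as well. The implicit function theorem gives $M[v]$. The same argument around a constant, with $M_0$ as the parameter, justifies the statement made after \eqref{M}.

Now let $v\in L^2(0,T;W^{1,2}_{0,\dv})$. The function $u=|M|^2-1$ satisfies
\[
\partial_tu+v\cdot\nabla u-\Delta u=2|\nabla M|^2u
\]
with zero initial and Neumann data. Testing with $u$ shows that $u=0$. Testing \eqref{LLG} with $-\Delta M$ gives
\[
\frac{d}{dt}\,\tfrac12\|\nabla M\|_{L^2}^2+\|M\times\Delta M\|^2_{L^2}=-\int_\Omega\nabla v:(\nabla M\odot\nabla M)\,dx .
\]
Since $\nabla M[v]$ is uniformly bounded, \eqref{Menergy} follows.
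\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bands}]
We regard all Eulerian fields as functions of $(a,t)$ through $x=X(a,t)$, which preserves volume. Put $5c=1-(1-d^{-2})^{1/2}$.

\smallskip\noindent{\bf Localization.}
Approximate $R$ in $L^1(Q)$ by a function that equals nonzero constants $R_i$ on finitely many disjoint small cylinders $Q_i\Subset Q$ and vanishes elsewhere. Let $\rho_i$ be the largest eigenvalue of $R_i$. Choose a unit vector $b_i$ such that $e_i=Fb_i/|Fb_i|$ is a corresponding eigenvector at the center of $Q_i$. If the approximation is good and the cylinders are small, \eqref{reduce} gives
\begin{equation}\label{local}
\Big\|R-\sum_i\rho_i\mathbf 1_{Q_i}(e_i\otimes e_i)^\circ\Big\|_{L^1}\le(1-4c)\|R\|_{L^1},\qquad\sum_i\rho_i|Q_i|\le2\|R\|_{L^1} .
\end{equation}
Let $t_*>0$ be the earliest time in the closures of the $Q_i$. We modify $X$ separately in each cylinder and write $\rho,b,e$ for $\rho_i,b_i,e_i$. Fix a unit vector $n\perp b$. We choose three parameters in this order: a small $\delta$, a large $K$, and a large $\lambda$. Constants $C$ do not depend on $K$ or $\lambda$.

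\smallskip\noindent{\bf The sheared layers.}
Let $F_\gamma=F(\mathbb I+\gamma\,b\otimes n)$. The function $|F_\gamma|^2=|F|^2+2\gamma\,Fb\cdot Fn+\gamma^2|Fb|^2$ is convex in $\gamma$. For large $K$, let $\alpha_K(a,t)$ be the positive solution of $|F_{\alpha_K}|=K$. It is smooth on $\bar Q_i$, and
\[
\alpha_K|Fb|=K+O(1),\qquad|\partial_t\alpha_K|\le CK .
\]
Put $N=2K^2w'(K^2)$ and $\ell=\rho/N$. By \eqref{W1}, $w$ is increasing, and $s\,w'(s)$ is increasing and unbounded for $s\ge2d$. So, for large $K$,
\begin{equation}\label{Nbound}
|\tau(F_\gamma F_\gamma^\top)|\le N\ \text{ if }|F_\gamma|\le K,\qquad
\tau(F_{\alpha_K}F_{\alpha_K}^\top)=N\big(e\otimes e+O(K^{-1})\big).
\end{equation}
Condition \eqref{W2} implies that $w$ grows faster than every power, and that
\begin{equation}\label{cheap}
\ell\,w(K^2)\to0,\qquad\ell K^q\to0\qquad\text{as }K\to\infty .
\end{equation}

Let $I\subset I'$ be concentric intervals in $\R/\mathbb Z$ of lengths $\ell$ and $(1+\delta)\ell$. Let $h_0$ be smooth with values in $[0,1]$, equal to $1$ on $I$ and to $0$ outside $I'$. Denote its mean by $\bar h_0$, and set
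\[
h=\frac{h_0-\bar h_0}{1-\bar h_0},\qquad H=\frac{h_0}{\bar h_0}.
\]
Then $h$ has mean zero, $-3\ell\le h\le1$, $h=1$ on $I$, and $|h|\le3\ell$ outside $I'$. The function $H$ has mean one. Choose $\chi\in C_c^\infty(Q_i;[0,1])$ with $|\{\chi<1\}\cap Q_i|\le\delta|Q_i|$, and put
\[
\gamma(a,t,y)=\chi(a,t)\,\alpha_K(a,t)\,h(y).
\]
By convexity and \eqref{cheap}, $|F_\gamma|\le K$ for large $K$. We claim that
\begin{equation}\label{meanstress}
\limsup_{K\to\infty}\int_{Q_i}\!\int_0^1\big|\tau(F_\gamma F_\gamma^\top)-\tau-\rho\chi H(y)\,e\otimes e\big|\,dy\,da\,dt\le C'\delta\rho|Q_i|
\end{equation}
with an absolute constant $C'$. For $y\notin I'$ we have $H=0$ and $|\gamma|\le CK\ell\to0$, so the integrand tends to zero uniformly. For $y\in I$ and $\chi=1$, the integrand is at most $N(\delta+CK^{-1})+C$ by \eqref{Nbound}, and this set has measure at most $\ell|Q_i|$. The remaining set has measure at most $2\delta\ell|Q_i|$, and there the integrand is at most $2N+C$. Since $\ell N=\rho$, this proves \eqref{meanstress}.

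\smallskip\noindent{\bf The new motion.}
Let $\psi_t$ be given by Lemma~\ref{lem:shear}(a) with amplitude $\chi\alpha_K$, and put $X'(a,t)=X(\psi_t(a),t)$. This is a motion that agrees with $X$ outside $Q_i$. Since $\psi_t-\mathrm{id}$ and its first two time derivatives are $O(\lambda^{-1})$, estimate \eqref{b1} holds for large $\lambda$.

We differentiate $X'$ and use $\nabla v'\circ X'=(\partial_t\nabla X')(\nabla X')^{-1}$. Because $b\perp n$, we find, uniformly on $Q_i$ and with $\gamma$ evaluated at $y=\lambda n\cdot a$,
\[
F'=F_\gamma+O(\lambda^{-1}),\qquad\nabla v'=\nabla v+(\partial_t\gamma)\,Fb\otimes F^{-\top}n+O(\lambda^{-1}).
\]
Here we have also used that passing from $a$ to $\psi_t(a)$ changes both $a$ and $y$ by $O(\lambda^{-1})$. Consequently, on $Q_i$,
\begin{align*}
|F'-F|+|\nabla v'-\nabla v|&\le CK|h(\lambda n\cdot a)|+o(1),\\
|W(F')-W(F)|&\le w(K^2)\,\mathbf 1_{I'}(\lambda n\cdot a)+CK\ell+o(1),
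\end{align*}
where $o(1)\to0$ uniformly as $\lambda\to\infty$. Since $\int_0^1|h|^q\,dy\le C\ell$, \eqref{cheap} gives \eqref{b2} once $K$ and then $\lambda$ are large.

By \eqref{meanstress} and periodic averaging, on $Q_i$ we have
\[
\tau'-\tau=\rho\chi H(\lambda n\cdot a)\,e\otimes e+\mathcal E,\qquad\|\mathcal E\|_{L^1(Q_i)}\le2C'\delta\rho|Q_i|,
\]
for large $K$ and $\lambda$. Together with \eqref{local}, this gives the first estimate in \eqref{b3} for small $\delta$. For the second, write on $Q_i$
\[
R-\tau'+\tau=(R-\rho\,e\otimes e)+\rho(1-\chi)\,e\otimes e-\mathcal E-\rho\chi\,(H-1)\,e\otimes e .
\]
Multiples of $\mathbb I$ do not contribute to $\|\dv(\cdot)\|_*$, so the first term is controlled by \eqref{local}. Summed over the cylinders, the second and third terms have $L^1$-norm at most $\frac c2\|R\|_{L^1}$ for small $\delta$.

For the last term we return to Eulerian coordinates. There $e\cdot\nabla(n\cdot Y)=n\cdot b/|Fb|=0$, so the tension is tangent to the layers, and
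\[
\dv\big(\rho\chi\,(H(\lambda n\cdot Y)-1)\,e\otimes e\big)=\big(H(\lambda n\cdot Y)-1\big)\dv(\rho\chi\,e\otimes e).
\]
The right-hand side is bounded uniformly in $\lambda$ and converges weakly to zero in $L^2(\Omega)$ at every time. It therefore tends to zero in $L^1(0,T;W^{-1,2})$, and hence in $\|\cdot\|_*$ by \eqref{star}. This proves \eqref{b3}.
\end{proof}

\end{document}
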